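\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hyp}{{}_0F_1^{(1)}}

\begin{document}

\title[Band matrices of fixed width]{Products of characteristic polynomials and
Bessel statistics for band matrices of fixed width in dimension $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex Gaussian band matrix on a torus of dimension $d\geq 3$. The band
width is large enough but stays fixed while the volume tends to infinity. For $n\geq2$
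we prove that the expectation of a product of $n$ characteristic polynomials of
$(X-z)(X-z)^*$ is given at the hard edge by the multivariate Bessel function ${}_0F_1$
of the Laguerre ensemble, averaged over one scale factor. This factor is deterministic
for generic parameters. We then weight the law of $X$ by $|\det(X-z)|^{2n}$, as in a
lattice theory with $n$ massless fermion flavours. Under this law the smallest singular
values, after unfolding, converge to the Bessel point process, and the singular vectors
are extended. This establishes the predictions of Leutwyler--Smilga and
Shuryak--Verbaarschot in a short-range lattice model. The sharp thresholds for the band
width in dimensions one and two are also found. The proofs combine a duality formula and
Gaussian domination with a maximum principle for the hard edge system of PDEs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

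\subsection{Random band matrices}
The rows and columns of a band matrix are labelled by the sites of a $d$-dimensional box
of side $L$, and its entries are negligible between sites at distance much larger than a
parameter $W$. For $d\geq3$, a large fixed $W$ is expected to produce the local spectral
statistics of the classical ensembles, however large $L$ may be \cite{spencer}.

Rigorous results on local statistics require $W$ to grow. Delocalization and universality
are known for $W\geq L^{1/2+c}$ when $d=1$ \cite{yy}, and for $W\geq L^c$ when $d\geq2$
\cite{dyyy2,dyyy3}. At fixed $W$ in three dimensions there are theorems on the density of
states \cite{dps} and on an effective sigma model \cite{dsz}. Bulk universality at bounded
connectivity has recently been announced for random regular graphs \cite{openai}, which
have no finite-dimensional geometry.

Our model is the following. Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\geq4$ even, and
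let $N=L^d$. The nearest neighbour Laplacian $\Delta$ satisfies
\[
-\Delta e_p=\omega(p)e_p,\qquad e_p(x)=e^{ip\cdot x},\qquad
\omega(p)=2\sum_{j=1}^d(1-\cos p_j),
\]
for the $N$ momenta $p\in(2\pi/L)\mathbb Z^d\cap(-\pi,\pi]^d$. Let
$X=(X_{xy})_{x,y\in\Lambda}$ have independent, centred, rotation invariant complex Gaussian
entries with $\E|X_{xy}|^2=S_{xy}$, where
\begin{equation}\label{profile}
S=(1+A)^{-1},\qquad A=A_0+\sum_{\nu\geq1}\varepsilon_\nu A_\nu,\qquad
A_0=-W^2\Delta,\qquad A_\nu=\frac{-\Delta}{\nu-\Delta}.
\end{equation}
Here $W\geq1$, $\varepsilon_\nu\geq0$ and $\sum_\nu\varepsilon_\nu\leq1$. The main case is
$\varepsilon=0$, which is the usual profile $(1-W^2\Delta)^{-1}$ of \cite{dps,sh14}. The
parameters $\varepsilon_\nu$ are needed only in Theorem \ref{theogeneric}. In all cases $S$
is a symmetric stochastic matrix with positive, exponentially decaying entries.

We fix $z\in\C$ with $|z|<1$ and put
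\[
Y=X-z=\sum_{j=1}^N\sigma_ju_jv_j^*,\qquad a=1-|z|^2,
\]
where $\sigma_1\leq\dots\leq\sigma_N$ are the singular values and $u_j,v_j$ are unit singular
vectors. The geometry enters through the single quantity
\begin{equation}\label{gL}
g_L=\frac1N\sum_{p\neq0}\frac1{W^2\omega(p)}\asymp
\begin{cases}L/W^2,&d=1,\\ (\log L)/W^2,&d=2,\\ 1/W^2,&d\geq3.\end{cases}
\end{equation}
For $d\geq3$ and fixed $W$ it has a limit $g$ as $L\to\infty$. When $d=3$,
$g=(0.2527\ldots)W^{-2}$.

\subsection{Products of characteristic polynomials}
Throughout the article $n\geq2$ is a fixed integer. Consider
\[
K_N(s_1,\dots,s_n)=\E\prod_{j=1}^n\det(YY^*-s_j).
\]
For the flat profile $S_{xy}=1/N$ and $z=0$, the matrix $NYY^*$ belongs to the Laguerre
ensemble with $\beta=2$. In that case, with $s=(s_1,\dots,s_n)$,
\begin{equation}\label{DL}
\lim_{N\to\infty}\frac{K_N(s/N^2)}{K_N(0)}=\hyp(n;-s);
\end{equation}
see Desrosiers and Liu \cite[Theorem 1.3]{dl}, who treat all $\beta$. The limit is the entire
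hypergeometric function of matrix argument which, for $s_j\geq0$, equals \cite{james}
\begin{equation}\label{james}
\hyp(n;s)=\int_{U(n)}e^{2\re\Tr hU}\,dU,\qquad h=\diag(\sqrt{s_1},\dots,\sqrt{s_n}).
\end{equation}

Desrosiers and Liu suggested that their limits are universal. For $\beta=2$, results of this
kind are known for invariant ensembles \cite{af} and, in the bulk, for Wigner matrices
\cite{sh11}. Both classes are of mean-field type. For band matrices, the closest results are
those of T.~Shcherbina and of M.~and T.~Shcherbina \cite{sh14,ss17,ss25}. They concern the
second correlation function of characteristic polynomials in dimension one, with
$W\to\infty$, and locate a transition at $W\asymp\sqrt L$.

The same question is central in the theory of lattice fermions. Introduce the weighted law
\begin{equation}\label{weighted}
d\PP_n=\frac{|\det Y|^{2n}}{K_N(0)}\,d\PP,
\end{equation}
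with expectation $\E_n$. If $n$ flavours of massless fermions are coupled to the Dirac-type
operator $\left(\begin{smallmatrix}0&Y\\-Y^*&0\end{smallmatrix}\right)$ and then integrated
out, $\PP_n$ is the resulting law of $X$, and $K_N(-m_1^2,\dots,-m_n^2)$ is the partition
function with masses $m_j$. For such theories in a phase with broken chiral symmetry,
Leutwyler and Smilga \cite{ls} predicted that the partition function at masses of order $1/N$
is the integral \eqref{james}. Shuryak and Verbaarschot \cite{sv} conjectured that the
smallest eigenvalues of the Dirac operator have exactly the random matrix law; see the review
\cite{vw}. This law is the Bessel process of order $n$, that is, the determinantal process
$0<\xi_1<\xi_2<\cdots$ with kernel
\[
\frac{J_n(\sqrt x)\sqrt y\,J_n'(\sqrt y)-\sqrt x\,J_n'(\sqrt x)J_n(\sqrt y)}{2(x-y)} .
\]
Symmetry breaking itself was proved by Salmhofer and Seiler \cite{sase} for certain strongly
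coupled lattice theories. Spencer \cite{spencer} has stressed that the exact mean-field form of
such finite volume limits is a further problem. We know of no earlier proof of random matrix
eigenvalue statistics for a lattice theory of this kind with couplings of fixed range.

\subsection{Main results}
The first four theorems are stated under the following hypothesis.
\begin{itemize}
\item[(F)] $d\geq3$, the parameters $W,\varepsilon,z$ are fixed, $L\to\infty$, and
$\delta:=\sqrt{2ng}+ng<a$.
\end{itemize}
For any $n$ and $z$, (F) holds once $W$ is large enough. For $d=3$, $n=2$ and $z=0$, every
$W\geq3/2$ will do.

At fixed $W$ the density of small singular values is not explicit, so a scale factor is needed.
Let $\ell=\lfloor\sqrt{\log L}\rfloor$, and let $J_{xy}$ be $(2\ell+1)^{-d}$ if
$|x-y|_\infty\leq\ell$ and $0$ otherwise. Set
\begin{equation}\label{rho}
\theta_{xy}=\frac{J_{xy}}{S_{xy}},\qquad
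\rho_L=\frac1{nN}\sum_{x,y}\theta_{xy}\Big(\frac{|X_{xy}|^2}{S_{xy}}-1\Big),
\end{equation}
and let $r_L$ be the point of $[a-\delta,a+\delta]$ nearest to $\rho_L$.

\begin{theorem}[Hard edge expectation]\label{theoexp}
Under {\rm(F)}, locally uniformly in $s\in\C^n$,
\[
\frac{K_N(s/N^2)}{K_N(0)}=\E_n\,\hyp(n;-r_Ls)+o(1).
\]
\end{theorem}

\begin{theorem}[Hard edge statistics]\label{theostat}
Assume {\rm(F)}. For every $k$, in distribution under $\PP_n$,
\[
4r_LN^2(\sigma_1^2,\dots,\sigma_k^2)\longrightarrow(\xi_1,\dots,\xi_k).
\]
In particular $(\sigma_j^2/\sigma_1^2)_{j\leq k}$ converges in distribution to
$(\xi_j/\xi_1)_{j\leq k}$.
\end{theorem}

The limit does not depend on $d$, $W$, $\varepsilon$ or $z$, and it carries no correction in
$1/W$. The corresponding singular vectors are spread over the whole torus.

\begin{theorem}[Extended states]\label{theoext}
Assume {\rm(F)}. Fix $s>0$ and let $I=\{j:N^2\sigma_j^2\leq s\}$. There is a constant $C$ such
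that, for every $f:\Lambda\to[-1,1]$ with $\sum_xf_x=0$, regarded as a diagonal matrix,
\[
\E_n\sum_{j\in I}\sum_{x}|u_j(x)|^4\leq\frac CN,\qquad
\E_n\sum_{j,l\in I}|u_j^*fu_l|^2\leq CL^{2-d}.
\]
The same bounds hold for the $v_j$.
\end{theorem}

The next result shows that the scale factor typically does not fluctuate.

\begin{theorem}[Deterministic scale]\label{theogeneric}
Fix $d\geq3$, $W$, and numbers $c_\nu>0$ with $\sum c_\nu\leq1$. Equip $\prod_\nu[0,c_\nu]$ with
the product of the uniform laws. For almost every $(\varepsilon,z)$ satisfying {\rm(F)}, the
variance of $r_L$ under $\PP_n$ tends to zero. Thus Theorems \ref{theoexp} and \ref{theostat}
hold with $r_L$ replaced by the number $\E_nr_L$. If $\delta<1$, the same is true for $z=0$ and
almost every $\varepsilon$.
\end{theorem}

Finally we let the width vary and allow any dimension.

\begin{theorem}[Threshold in every dimension]\label{theothreshold}
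Let $d\geq1$ and $z$ be fixed, and let $W$ and $\varepsilon$ depend on $L\to\infty$.
\begin{itemize}
\item[(1)] If $g_L\to0$, the conclusions of Theorems \ref{theoexp} and \ref{theostat} hold with
$r_L=1-|z|^2$.
\item[(2)] If $g_L\to\infty$, then $K_N(s/N^2)/K_N(0)\to1$ locally uniformly, and
$N\sigma_1\to\infty$ in $\PP_n$-probability.
\end{itemize}
\end{theorem}

By \eqref{gL}, the transition takes place at $W\asymp\sqrt L$ when $d=1$ and at
$W\asymp\sqrt{\log L}$ when $d=2$. In particular the assumption $d\geq3$ in (F) is necessary.

Let us be precise about the scope of these results. The statements on $K_N$ concern the band
matrix with independent entries. The statements on singular values and vectors concern $\PP_n$,
which is not a small perturbation of $\PP$. They do not settle the extended states conjecture for
the unweighted matrix, which corresponds to $n=0$.

\subsection{Organization of the article and proofs}
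Section \ref{secdual} rewrites $K_N$ as the partition function of a positive spin system with
$n\times n$ matrix spins. This is the familiar fermionic duality, as used for instance in
\cite{bh,sh14,spencer,ss25}. Gaussian domination \cite{fss} applies to this system and yields
long range order, in the spirit of \cite{sase}.

Long range order determines neither the limit of $K_N$ nor the singular values. The main work is
therefore in Section \ref{secloop}. We carry Gaussian domination back to the matrix $X$ and
integrate by parts along the kernel $J$, whose range is much larger than $W$. This produces the
loop equations of the Laguerre ensemble, except for one term. The Bochner-type identity behind
H\"ormander's $L^2$ estimates \cite{hor} shows that this term is the slowly varying quantity
$\rho_L$. The limiting equations are the hard edge PDEs of \cite[Section 5]{dl} at a negative value
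of the parameter, and a maximum principle shows that they determine the point process. The strategy
of identifying a limit by its loop equations is that of Bourgade and Huang \cite{bohu}, who treat the
bulk and the soft edge. The use of flat eigenvectors to compare a band matrix with a mean-field one
goes back to \cite{beyy}.

The theorems are proved in Section \ref{seclimits}. Section \ref{secremarks} lists what remains open.

We write (G) for the regime $g_L\to0$ of Theorem \ref{theothreshold}. Constants $C$ may depend on
$n$, $d$ and fixed spectral parameters, and under (F) also on $W$. Estimates are meant for large $L$.

\section{Duality and Gaussian domination}\label{secdual}

\subsection{The dual integral}
A \emph{field} is a family $f=(f_x)_{x\in\Lambda}$ of complex $n\times n$ matrices. We write
\[
|f_x|^2=\Tr f_x^*f_x,\qquad (f,f')=\sum_x\Tr f_x^*f'_x,\qquad \|f\|^2=(f,f).
\]
Operators on $\Lambda$ act on fields entry by entry, and a single matrix is identified with a constant
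field. For two fields $h,h'$ let
\[
Z(h,h')=\E\det\begin{pmatrix}\bigoplus_xh_x&Y\otimes1_n\\-Y^*\otimes1_n&\bigoplus_xh'_x\end{pmatrix},
\qquad Z(h)=Z(h,h^*).
\]
Let $Q$ be the field whose $n^2$ components are independent, centred, rotation invariant complex
Gaussian vectors with covariance $S$.

\begin{proposition}[Duality]\label{duality}
For any real symmetric positive definite $S$ with positive entries,
\[
Z(h,h')=\E\prod_x\det\big((h_x+Q_x)(h'_x+Q_x^*)+|z|^2\big).
\]
\end{proposition}

\begin{proof}
Write the determinant as a Berezin integral in variables
$\bar\psi_x^b,\psi_x^b,\bar\chi_x^b,\chi_x^b$, $1\leq b\leq n$. The factor containing $X$ has mean
\[
\E\exp\sum_{x,y,b}\big(X_{xy}\bar\psi_x^b\chi_y^b-\overline{X_{xy}}\,\bar\chi_y^b\psi_x^b\big)
=\exp\sum_{x,y,b,c}S_{xy}\,\bar\psi_x^b\psi_x^c\,\bar\chi_y^c\chi_y^b .
\]
This is also the mean of $\exp\sum_x(\bar\psi_xQ_x\psi_x+\bar\chi_xQ_x^*\chi_x)$. After this
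replacement the Berezin integral factorizes over the sites, and the site $x$ contributes
$\det\left(\begin{smallmatrix}h_x+Q_x&-z\\ \bar z&h'_x+Q_x^*\end{smallmatrix}\right)$.
\end{proof}

Put $w(q)=\det(qq^*+|z|^2)$. By the Cauchy--Binet formula, $w$ is a sum of squared moduli of
holomorphic polynomials in $q$, so $\log w$ is plurisubharmonic. The same formula and the
Cauchy--Schwarz inequality give
\begin{equation}\label{CS}
|Z(h,h')|^2\leq Z(h)\,Z({h'}^*).
\end{equation}
For a constant field $h$, let $\la\cdot\ra_h$ be the expectation for the probability measure
proportional to
\[
e^{-(Q-h,\,S^{-1}(Q-h))}\prod_xw(Q_x)\,dQ_x ,
\]
and let $\la\cdot\ra=\la\cdot\ra_0$. The latter measure is invariant under translations of $\Lambda$
and under $Q\mapsto UQV$ with $U,V\in U(n)$. Define
\[
M_p=\frac1N\sum_xe_p(x)Q_x,\qquad M=M_0,\qquad\text{so that}\qquad\sum_p|M_p|^2=\frac{\|Q\|^2}N .
\]
On the matrix side, define
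\[
\lambda_j=N^2\sigma_j^2,\qquad\zeta_L(s)=\prod_{j=1}^N\Big(1+\frac s{\lambda_j}\Big).
\]
Since $S^{-1}$ fixes constants, a shift of $Q$ in Proposition \ref{duality} gives, for $s_j\geq0$ and
$h=\diag(\sqrt{s_j})$,
\begin{equation}\label{laplace}
\frac{K_N(-s/N^2)}{K_N(0)}=\E_n\prod_{j=1}^n\zeta_L(s_j)=\frac{Z(h/N)}{Z(0)}
=e^{-|h|^2/N}\big\la e^{2\re\Tr hM}\big\ra .
\end{equation}

\subsection{Gaussian domination}
We use the following theorem of Fr\"ohlich, Simon and Spencer \cite{fss}; see also
\cite[Chapter 10]{fv}. If $L$ is even and $\kappa$ is a finite positive measure on a Euclidean space,
then
\begin{equation}\label{FSS}
\gamma\longmapsto\int\exp\Big\{-\sum_{x\sim y}|\varphi_x-\varphi_y-\gamma_x+\gamma_y|^2\Big\}
\prod_x\kappa(d\varphi_x)\quad\text{is maximal at }\gamma=0 .
\end{equation}
The sum runs over the edges of $\Lambda$. (The case of non-compact support follows from the compact
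case by monotone convergence.) For a field or a scalar function $f$ of mean zero, let
\[
\|f\|_*^2=\big(f,(1+A_0^{-1})f\big).
\]

\begin{lemma}\label{domination}
Let $h$ be a constant field and $f$ a field of mean zero. Then
\begin{equation}\label{GD}
\big\la e^{2\re(f,Q)}\big\ra_h\leq e^{(f,A_0^{-1}f)},\qquad Z(h+f)\leq Z(h)\,e^{4\|f\|_*^2}.
\end{equation}
Moreover,
\begin{equation}\label{IR}
\la|M_p|^4\ra^{1/2}\leq\frac C{NW^2\omega(p)}\qquad(p\neq0).
\end{equation}
\end{lemma}

\begin{proof}
By dominated convergence we may assume that finitely many $\varepsilon_\nu$ are non-zero. For each of
them, $e^{-\varepsilon_\nu(Q,A_\nu Q)}$ is a constant multiple of
\[
\int\exp\Big\{-\varepsilon_\nu\|Q-Q^{(\nu)}\|^2
-\frac{\varepsilon_\nu}\nu\big(Q^{(\nu)},-\Delta Q^{(\nu)}\big)\Big\}\,dQ^{(\nu)} .
\]
Hence $\la\cdot\ra_h$ is a marginal of a measure of the form appearing in \eqref{FSS}, with
$\varphi_x=(WQ_x,(\sqrt{\varepsilon_\nu/\nu}\,Q_x^{(\nu)})_\nu)$. Choosing
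$\gamma=(WA_0^{-1}f,0)$ gives the first inequality in \eqref{GD}. It says that the entries of $M_p$ are
sub-Gaussian, and \eqref{IR} follows. Finally,
\[
\frac{Z(h+f)}{Z(h)}=e^{-(f,S^{-1}f)}\big\la e^{2\re(S^{-1}f,Q)}\big\ra_h
\leq\exp\big(f,S^{-1}(S^{-1}-A_0)A_0^{-1}f\big),
\]
and $0\leq S^{-1}-A_0\leq2$.
\end{proof}

\subsection{The zero mode}
We can write $\prod_xw(Q_x)=\sum_{j=0}^{nN}|z|^{2(nN-j)}P_j(Q)$, where $P_j\geq0$ is homogeneous of
degree $2j$ and does not depend on $z$. Polar coordinates show that under $\la\cdot\ra$
\begin{equation}\label{gamma}
T:=(Q,S^{-1}Q)\ \text{ has a Gamma law of random shape }n^2N+\mathsf j ,
\end{equation}
where $\mathsf j=j$ with probability proportional to $|z|^{2(nN-j)}\E P_j(Q)$, $0\leq j\leq nN$. So
$\la e^{tT/N}\ra$ is bounded for each fixed $t$. Since $|M|^2\leq\|Q\|^2/N\leq T/N$, the laws of $M$ are
tight, and \eqref{laplace} gives
\begin{equation}\label{tight}
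\E_n\,\zeta_L(s)^n\leq C\qquad(s\geq0\text{ fixed}).
\end{equation}
These bounds are uniform in $W$, $\varepsilon$ and $z$.

\begin{proposition}[Limits of the zero mode]\label{zeromode}
Let $M_\infty$ be a subsequential limit in law of $M$ under $\la\cdot\ra$. Almost surely:
\begin{itemize}
\item[(1)] under {\rm(F)}, $|M_\infty|^2/n\in[a-\delta,a+\delta]$;
\item[(2)] under {\rm(G)}, $M_\infty M_\infty^*=a1_n$;
\item[(3)] if $g_L\to\infty$, $M_\infty=0$.
\end{itemize}
Under {\rm(G)} we also have $Q_0Q_0^*\to a1_n$ in probability.
\end{proposition}

\begin{proof}
Shift the Gaussian field by $\sqrt a\,1_n$ and apply Jensen's inequality. As $\log w$ is
plurisubharmonic and $w(\sqrt a\,1_n)=1$,
\[
Z(0)\geq\exp\big\{-nNa+N\,\E\log w(Q_0+\sqrt a\,1_n)\big\}\geq e^{-nNa}.
\]
Let $V(t)=t-1-\log t\geq0$ and $\mathcal V=\sum_x\Tr V(Q_xQ_x^*+|z|^2)$. Then
$\prod_xw(Q_x)=\exp(\|Q\|^2-nNa-\mathcal V)$. By \eqref{gamma}, the event
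$\Omega=\{|M|^2\leq n^2+n+1\}$ has probability tending to one. Integrating over the independent Fourier
modes of the Gaussian field, and using $A\geq A_0$, we get
\[
\la e^{\mathcal V}1_\Omega\ra\leq\E\big[e^{\|Q\|^2}1_\Omega\big]
\leq CN^{n^2}\prod_{p\neq0}\Big(1+\frac1{W^2\omega(p)}\Big)^{n^2}\leq CN^{n^2}e^{n^2Ng_L}.
\]
Hence, with probability tending to one,
\begin{equation}\label{Vbound}
\mathcal V/N\leq n^2g_L+N^{-1/2}.
\end{equation}

(1) Let $t=\|Q\|^2/(nN)+|z|^2$. By convexity, \eqref{Vbound} gives $V(t)\leq ng+o(1)$. For $y\geq0$ we
have $V(1+y+y^2/2)\geq y^2/2$, and $V(1-y)\geq y^2/2$ if $y<1$. Therefore
\[
a-\sqrt{2ng}-o(1)\leq\frac{\|Q\|^2}{nN}\leq a+\delta+o(1).
\]
Now average the first inequality in \eqref{GD} over a complex Gaussian $f$ with covariance $\tau=L^{-5/2}$
on the space of mean zero fields. Since $\tau/\omega(p)\to0$ uniformly in $p\ne0$,
\[
\big\la e^{\tau\|Q-M\|^2}\big\ra\leq\prod_{p\neq0}\Big(1-\frac\tau{W^2\omega(p)}\Big)^{-n^2}
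=e^{\tau N(n^2g+o(1))}.
\]
As $\tau N\to\infty$, we have $\|Q-M\|^2/N\leq n^2g+o(1)$ with probability tending to one. It remains to use
$\|Q\|^2=N|M|^2+\|Q-M\|^2$.

(2) By \eqref{Vbound} and translation invariance, $Q_0Q_0^*\to a1_n$ in probability. By \eqref{IR},
$\la|Q_0-M|^2\ra=\sum_{p\neq0}\la|M_p|^2\ra\leq Cg_L\to0$.

(3) This is Mermin's argument \cite{mermin}. Write
$H=(Q,AQ)=\frac12\sum_{x,y}c_{xy}|Q_x-Q_y|^2$, where $c_{xy}\geq0$. Let $D_x$ generate the rotation
$Q_x\mapsto e^{it}Q_x$, and let $D=\sum_x\bar e_p(x)D_x$. Integration by parts gives
$\la D\Phi\ra=\la\Phi\,DH\ra$ for polynomials $\Phi$. Since $A\leq2A_0$,
\[
\la|DH|^2\ra=\sum_{x,y}c_{xy}|e_p(x)-e_p(y)|^2\la\re\Tr Q_x^*Q_y\ra\leq CNW^2\omega(p).
\]
For $\Phi=\Tr M^*M_p$ one finds $D\Phi=i(|M|^2-|M_p|^2)$. Thus
\[
\big(\la|M|^2\ra-\la|M_p|^2\ra\big)^2\leq CNW^2\omega(p)\,\la|M|^2|M_p|^2\ra .
\]
Suppose that $\la|M|^2\ra\geq2c>0$ along a subsequence. Only boundedly many $p$ satisfy
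$\la|M_p|^2\ra>c$. Summing over the others shows that the sum defining $g_L$ stays bounded once a
bounded number of terms is removed. Each removed term is at most a constant times the largest remaining
one, because $\omega(p)\asymp|p|^2$. So $g_L$ is bounded, which is a contradiction.
\end{proof}

\section{Asymptotic methods for the weighted ensemble}\label{secloop}

In this section either (F) or (G) holds. Under (F), the quantities $J$, $\theta$ and $\rho_L$ are those
of \eqref{rho}. Under (G) we set instead
\[
J=S,\qquad\theta_{xy}=1,\qquad\rho_L=a .
\]
In both cases $J_{xy}=N^{-1}\sum_p\hat J(p)e_p(x)\bar e_p(y)$, with $\hat J$ real and
$|\hat J|\leq\hat J(0)=1$. Moreover
\begin{equation}\label{epsL}
\epsilon_L:=\frac1{N^2}\sum_{p\neq0}|\hat J(p)|\,\|e_p\|_*^2
=\frac1N\sum_{p\neq0}|\hat J(p)|\Big(1+\frac1{W^2\omega(p)}\Big)\longrightarrow0 .
\end{equation}
Indeed, $\epsilon_L\leq g_L$ under (G). Under (F), the momenta with $|p|\leq t$ contribute $O(t^{d-2})$,
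while $|\hat J(p)|\leq C/(\ell t)$ for $|p|>t$.

The Neumann series of $S$ has non-negative terms. Keeping one shortest path from $x$ to $y$ gives
$S_{xy}\geq c^{1+|x-y|_1}$ with $c=c(d,W)>0$. Consequently,
\begin{equation}\label{theta}
\sum_{x,y}(\theta_{xy}^2+\theta_{xy}^4)\leq N^{1+o(1)}\qquad\text{under (F)}.
\end{equation}

\subsection{Infrared bounds for resolvents}
For $s\geq0$ and $\eta=\sqrt s/N$, let
\[
G_s=\eta(YY^*+\eta^2)^{-1},\qquad\tilde G_s=\eta(Y^*Y+\eta^2)^{-1},\qquad R_s=Y^*(YY^*+\eta^2)^{-1}.
\]
Scalar functions on $\Lambda$ are regarded as diagonal matrices, and we set
$B_f(s,t)=\Tr(R_sfR_t^*\bar f)$.

\begin{lemma}\label{resolvent}
Fix $s>0$ and $t\geq0$. For every $f:\Lambda\to\C$ of mean zero, each of the non-negative random variables
\[
|\Tr G_sf|^2,\quad|\Tr\tilde G_sf|^2,\quad\Tr(G_sfG_s\bar f),\quad\Tr(\tilde G_sf\tilde G_s\bar f),\quad
\frac{|B_f(s,t)+B_f(t,s)|}{\zeta_L(s)}
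\]
has $\PP_n$-expectation at most $C\|f\|_*^2$.
\end{lemma}

\begin{proof}
Normalize $\|f\|_*=1$, and allow $s=0$ for the moment. For scalar functions $f_1,f_2$ of mean zero let
\begin{align*}
\mathcal P(f_1,f_2)&=\frac1{\det YY^*}\det\begin{pmatrix}\eta+f_1&Y\\-Y^*&\eta+f_2\end{pmatrix}\\
&=\zeta_L(s)\det\left(1+\begin{pmatrix}G_s&-R_s^*\\R_s&\tilde G_s\end{pmatrix}
\begin{pmatrix}f_1&0\\0&f_2\end{pmatrix}\right).
\end{align*}
The complex conjugate of $\mathcal P(f_1,f_2)$ is $\mathcal P(\bar f_1,\bar f_2)$. Since $n\geq2$,
\[
\E_n|\mathcal P(f_1,f_2)|^2=\frac{Z(h_1,h_2)}{Z(0)},\qquad h_j=\diag(\eta+f_j,\eta+\bar f_j,0,\dots,0).
\]
By \eqref{CS}, \eqref{GD} and \eqref{tight}, this is bounded when $\|f_1\|_*,\|f_2\|_*\leq2$. By Cauchy's
estimates, the Taylor coefficients in $t_1,t_2$ of
\[
\mathcal P(t_1f+t_2\bar f,0),\qquad\mathcal P(0,t_1f+t_2\bar f),\qquad\mathcal P(t_1f,t_2\bar f)
\]
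are bounded in $L^2(\PP_n)$. As $\zeta_L(s)\geq1$, the same is true of
\[
\Tr G_sf,\qquad|\Tr G_sf|^2-\Tr(G_sfG_s\bar f),\qquad\Tr G_sf\,\Tr\tilde G_s\bar f+B_f(s,s),
\]
and of the first two expressions with $\tilde G_s$ in place of $G_s$. This proves the first four bounds.
It also gives $\E_n|B_f(s,s)|\leq C$ for every $s\geq0$.

Now let $s>0$ and $R'=R_s-R_t$. Then
\[
B_f(s,t)+B_f(t,s)=B_f(s,s)+B_f(t,t)-\Tr(R'f{R'}^*\bar f).
\]
Both $G_s$ and $\tilde G_s$ have the eigenvalues $\gamma_j=N\sqrt s/(\lambda_j+s)$. Furthermore
$R'=\sum_j\gamma'_jv_ju_j^*$, where
\[
\Big(\frac{\gamma_j'}{\gamma_j}\Big)^2=\frac{(t-s)^2\lambda_j}{s(\lambda_j+t)^2}
\leq\frac{(t-s)^2}{s\lambda_1}\leq C\zeta_L(s).
\]
Therefore
\begin{align*}
|\Tr(R'f{R'}^*\bar f)|&\leq C\zeta_L(s)\sum_{j,l}\gamma_j\gamma_l\,|u_j^*fu_l|\,|v_j^*fv_l|\\
&\leq C\zeta_L(s)\big(\Tr(G_sfG_s\bar f)+\Tr(\tilde G_sf\tilde G_s\bar f)\big),
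\end{align*}
and the last bound follows.
\end{proof}

\subsection{The scale factor}
Let $\partial_{xy}$ and $\bar\partial_{xy}$ be the Wirtinger derivatives in $X_{xy}$, and let
$\phi_s=\log\det(YY^*+s/N^2)$. Direct differentiation gives
\begin{equation}\label{derivatives}
\partial_{xy}\phi_s=(R_s)_{yx},\qquad\bar\partial_{xy}(R_s)_{yx}=(G_s)_{xx}(\tilde G_s)_{yy}.
\end{equation}
Let $\E_{n,s}$ be the expectation for the law proportional to $e^{n\phi_s}d\PP$, so that $\E_{n,0}=\E_n$.
By \eqref{tight}, for any $\Phi\geq0$,
\begin{equation}\label{transfer}
\E_n\Phi\leq\E_n[\zeta_L(s)^n\Phi]\leq C\,\E_{n,s}\Phi .
\end{equation}
By the Cauchy--Binet formula, $e^{n\phi_s}$ is a sum of squared moduli of polynomials in $(X,z)$, each of
degree at most $n$ in any one entry of $X$. Hence $\phi_s$ is plurisubharmonic in $(X,z)$. Since the powers
of $X_{xy}$ are orthogonal and $\E|X_{xy}|^{2j+2}=(j+1)S_{xy}\E|X_{xy}|^{2j}$, we also obtain
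\begin{equation}\label{entry}
\E_{n,s}|X_{xy}|^2\leq(n+1)S_{xy}\qquad(s\geq0).
\end{equation}

The term of the loop equations that has to be identified is
\[
\mathcal X_s=\frac1N\sum_{x,y}\theta_{xy}X_{xy}(R_s)_{yx}.
\]
The next lemma shows that it is asymptotically independent of $s$. We write
$m(s)=\sum_j(\lambda_j+s)^{-1}$, and note that $sm(s)\leq\zeta_L(s)$.

\begin{lemma}\label{selfaveraging}
For every $s>0$, $\E_n|\mathcal X_s-\rho_L|\to0$.
\end{lemma}

\begin{proof}
Assume (F). Let $\mathcal E=\sum\theta_{xy}X_{xy}\partial_{xy}$ and $\Theta=nN\rho_L$. Gaussian integration
by parts gives $\E[\mathcal E\Phi]=\E[\Theta\Phi]$. Put
\[
\Upsilon=\Theta-n\,\mathcal E\phi_s=nN(\rho_L-\mathcal X_s)
\]
and take $\Phi=e^{n\phi_s}\overline\Upsilon$. The result is the identity
\[
\E_{n,s}|\Upsilon|^2=\E_{n,s}[\mathcal E\overline\Upsilon]
=\E_{n,s}\sum_{x,y}\theta_{xy}^2\frac{|X_{xy}|^2}{S_{xy}}-n\,\E_{n,s}[\mathcal E\bar{\mathcal E}\phi_s].
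\]
Here $\mathcal E\bar{\mathcal E}\phi_s$ is the Levi form of $\phi_s$ in the direction
$(\theta_{xy}X_{xy})$, so it is non-negative. By \eqref{entry} and \eqref{theta},
$\E_{n,s}|\mathcal X_s-\rho_L|^2\leq N^{-1+o(1)}$. Now apply \eqref{transfer}.

Assume (G), and let $D=z\partial_z$. Since $X=Y+z$,
\[
\mathcal X_s=1-\frac{sm(s)}N-\frac{D\phi_s}N .
\]
By \eqref{tight} and \eqref{transfer}, it suffices to prove $\E_{n,s}|N^{-1}D\phi_s-|z|^2|^2\to0$. This is
trivial if $z=0$. Otherwise let
\[
\alpha=\frac1{nN}\,D\sum_x\log w(Q_x)=\frac1{nN}\sum_x\Tr\frac{|z|^2}{Q_xQ_x^*+|z|^2}.
\]
Both $\alpha$ and $\bar D\alpha$ lie in $[0,1]$. Apply $D$ and $D\bar D$ to the two sides of Proposition
\ref{duality} at $h=h'=\eta1_n$. As $D\bar D\phi_s\geq0$,
\[
\E_{n,s}\Big[\frac{D\phi_s}N\Big]=\la\alpha\ra_h,\qquad
\E_{n,s}\Big|\frac{D\phi_s}N\Big|^2\leq\la\alpha^2\ra_h+\frac1N .
\]
By Proposition \ref{zeromode}, $\alpha\to|z|^2$ in probability under $\la\cdot\ra$. The same holds under
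$\la\cdot\ra_h$, whose density with respect to $\la\cdot\ra$ is at most $e^{2\sqrt s\re\Tr M}$ and is therefore
bounded in $L^2$. The claim follows.
\end{proof}

\begin{lemma}\label{secondmoment}
Under {\rm(F)}, $n^2\,\E_n\rho_L^2=\la|M|^4\ra+o(1)$. In particular $\rho_L$ is tight.
\end{lemma}

\begin{proof}
Apply Proposition \ref{duality} with $h=h'=0$ to the profile $S+tJ$, and differentiate both Gaussian
densities twice at $t=0$. This gives
\begin{multline*}
\E_n\Big[(nN\rho_L)^2+\sum_{x,y}\theta_{xy}^2\Big(1-\frac{2|X_{xy}|^2}{S_{xy}}\Big)\Big]\\
=\big\la\tilde\Theta^2+n^2\Tr J^2S^{-2}-2(Q,J^2S^{-3}Q)\big\ra ,
\end{multline*}
where $\tilde\Theta=(Q,JS^{-2}Q)-n^2\Tr JS^{-1}$ and the products of $J$ and $S$ are operator products. Under
(F) the operator $S^{-1}$ is bounded. By \eqref{theta}, \eqref{entry} and \eqref{gamma}, all terms other than
the two squares are $o(N^2)$. In Fourier variables,
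\[
\Big|\frac{\tilde\Theta}N-|M|^2\Big|\leq C\sum_{p\neq0}|\hat J(p)|\,|M_p|^2+\frac CN\sum_p|\hat J(p)|.
\]
By \eqref{IR} and \eqref{epsL}, the right-hand side tends to zero in $L^2$.
\end{proof}

\subsection{PDEs at the hard edge}
Let $\mathcal Z$ be the closure, for locally uniform convergence on $\C$, of the set of polynomials
$\prod_j(1+s/\lambda_j)$ with $\lambda_j>0$. Every $\zeta\in\mathcal Z$ satisfies $\zeta(0)=1$ and
$|\zeta(s)|\leq\zeta(|s|)$, and $|\zeta(s)|\geq1$ for $\re s\geq0$. On $[0,\infty)$ the function $1/\zeta$ is
positive, non-increasing and convex.

By \eqref{tight}, Montel's theorem and Lemma \ref{secondmoment}, the laws of $(\zeta_L,\rho_L)$ under $\PP_n$
are tight in $\mathcal Z\times\mathbb R$. To a probability law on $\mathcal Z$ we attach the functions
\[
F_k(s_1,\dots,s_k)=\E\prod_{l=1}^k\zeta(s_l)^{-1},\qquad k\geq0 .
\]
They are symmetric, bounded and continuous on $[0,\infty)^k$, and holomorphic where all $\re s_l>0$. Define
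\[
\mathcal D_j=s_j\partial_j^2-(n+k-1)\partial_j+\sum_{l\neq j}\frac{s_j\partial_j-s_l\partial_l}{s_j-s_l},
\qquad\partial_j=\frac\partial{\partial s_j},
\]
and consider, for a real number $\rho$, the system
\begin{equation}\label{PDE}
\mathcal D_jF_k=\rho F_k\quad\text{on }(0,\infty)^k,\qquad1\leq j\leq k<\infty .
\end{equation}
By symmetry, $\mathcal D_jF_k$ extends continuously to points with equal coordinates. In the variables
$-\rho s_j$, this is the hard edge system of \cite[Section 5]{dl} with $\beta=2$ and Laguerre parameter
$-n-k$.

\begin{proposition}[Limiting PDEs]\label{limitPDE}
Let $(\zeta,\rho)$ be a subsequential limit in law of $(\zeta_L,\rho_L)$. Almost surely, the conditional law of
$\zeta$ given $\rho$ satisfies \eqref{PDE}.
\end{proposition}

\begin{proof}
Fix distinct $s_1,\dots,s_k>0$, an index $j$, and a real function $\chi\in C_c^1(\mathbb R)$. Put $s=s_j$ and
$\Pi=\prod_l\zeta_L(s_l)^{-1}$. The function
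\[
|\det Y|^{2n}\,\Pi=\exp\Big\{(n+k)\phi_0-\sum_l\phi_{s_l}\Big\}
\]
is smooth in $X$, and it and its derivatives grow at most polynomially. Using
$\E[X_{xy}\Phi]=S_{xy}\E[\bar\partial_{xy}\Phi]$ and \eqref{derivatives}, and taking real parts, we obtain
\begin{multline}\label{loop}
\E_n\big[\chi(\rho_L)\,\Pi\,\re\mathcal X_s\big]
=\E_n\Big[\chi(\rho_L)\,\Pi\Big(\mathcal A+(n+k)\mathcal B(0)-\sum_{l=1}^k\mathcal B(s_l)\Big)\Big]\\
+\frac1{nN^2}\,\E_n\Big[\chi'(\rho_L)\,\Pi\,\re\sum_{x,y}\theta_{xy}^2X_{xy}(R_s)_{yx}\Big].
\end{multline}
Here
\begin{align*}
\mathcal A&=\frac1N\sum_{x,y}J_{xy}(G_s)_{xx}(\tilde G_s)_{yy}
=\frac1{N^2}\sum_p\hat J(p)\Tr(G_se_p)\Tr(\tilde G_s\bar e_p),\\
\mathcal B(t)&=\frac1N\sum_{x,y}J_{xy}\re\big((R_s)_{yx}\overline{(R_t)_{yx}}\big)
=\frac1{2N^2}\sum_p\hat J(p)\big(B_{e_p}(s,t)+B_{e_p}(t,s)\big).
\end{align*}
The last term of \eqref{loop} is absent under (G), where $\rho_L$ is constant. Under (F) it is at most
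$N^{-1/2+o(1)}$ in absolute value. This follows from the Cauchy--Schwarz inequality, \eqref{theta},
\eqref{entry} and the bound $\Tr R_sR_s^*\leq N^2m(s)$.

Since $0\leq\Pi\leq\zeta_L(s)^{-1}\leq1$, Lemma \ref{resolvent} shows that the terms with $p\neq0$ contribute
$O(\epsilon_L)$ to \eqref{loop}. The terms with $p=0$ in $\mathcal A$ and $\mathcal B(t)$ are, respectively,
\[
sm(s)^2\qquad\text{and}\qquad
\sum_i\frac{\lambda_i}{(\lambda_i+s)(\lambda_i+t)}=\frac{sm(s)-tm(t)}{s-t}.
\]
The second expression equals $m(s)$ at $t=0$ and $m(s)+sm'(s)$ at $t=s$. The $p=0$ part of the inner bracket
in \eqref{loop} is thus
\[
s\big(m(s)^2-m'(s)\big)+(n+k-1)m(s)-\sum_{l\neq j}\frac{sm(s)-s_lm(s_l)}{s-s_l}=\frac{\mathcal D_j\Pi}\Pi ,
\]
because $\partial_l\Pi=-m(s_l)\Pi$. With Lemma \ref{selfaveraging} and \eqref{epsL} we conclude that
\[
\E_n\big[\chi(\rho_L)(\mathcal D_j\Pi-\rho_L\Pi)\big]\longrightarrow0 .
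\]
By Cauchy's estimates for $1/\zeta$ in the right half-plane, the integrand is a bounded continuous function on
$\mathcal Z\ti\mathbb R$. So its expectation under the limit law vanishes. Since $\chi$ is arbitrary, the
conditional law satisfies \eqref{PDE} almost surely at all points with distinct rational coordinates, and then
everywhere by continuity.
\end{proof}

\begin{proposition}[Uniqueness]\label{uniqueness}
For $\rho\geq0$, at most one law on $\mathcal Z$ satisfies \eqref{PDE}. For $\rho<0$ there is none.
\end{proposition}

\begin{proof}
Since $F_1$ is positive, convex and non-increasing, the equation $sF_1''-nF_1'=\rho F_1$ forces $\rho\geq0$.

Take two laws satisfying \eqref{PDE}. We show by induction that their functions $F_k$ agree, starting from
$F_0=1$. Let $\Psi$ be the difference of the two functions $F_k$. Setting one variable to zero turns $F_k$ into
$F_{k-1}$, so $\Psi$ vanishes on the boundary of $[0,\infty)^k$.

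Suppose that $\Psi$ is positive somewhere. As $\Psi$ is bounded, for small $\tau>0$ the symmetric function
$\Psi_\tau=\Psi-\tau\sum_js_j$ attains a positive maximum at an interior point. At this point its gradient vanishes
and its Hessian is negative semi-definite. Hence $s_j\partial_j^2\Psi_\tau\leq0$ there. The divided difference
$(s_j-s_l)^{-1}(s_j\partial_j-s_l\partial_l)\Psi_\tau$ is zero there if $s_j\neq s_l$, and equals
$\frac12s_j(\partial_j-\partial_l)^2\Psi_\tau\leq0$ if $s_j=s_l$. So $\mathcal D_j\Psi_\tau\leq0$ at the maximum.
On the other hand $\mathcal D_j\sum_ls_l=-n$, which gives
\[
\mathcal D_j\Psi_\tau=\rho\Psi+\tau n>0
\]
at the same point. This contradiction shows that $\Psi\leq0$, and likewise $\Psi\geq0$.

The bounded variables $\zeta(s)^{-1}$, $s>0$, thus have the same joint moments under both laws, and the laws
coincide.
\end{proof}

\section{Scaling limits}\label{seclimits}

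\subsection{Laguerre ensemble}
We first identify the solution of \eqref{PDE}. Take $S_{xy}=J_{xy}=1/N$, $z=0$ and $\rho_L=1$. The bound
\eqref{tight} then follows from \eqref{DL}. In the proof of Proposition \ref{limitPDE} only $p=0$ occurs, and
$\mathcal X_s=1-sm(s)/N$. So every subsequential limit of $\zeta_L$ satisfies \eqref{PDE} with $\rho=1$. By
Proposition \ref{uniqueness}, $\zeta_L$ converges in law to a limit $\zeta_*$.

Under $\PP_n$, the numbers $N\sigma_j^2$ now form the $\beta=2$ Laguerre ensemble with weight $x^ne^{-x}$. By the
classical hard edge limit \cite{for} and Hurwitz's theorem, the zeros of $\zeta_*$ are distributed as
$(-\xi_j/4)_{j\geq1}$. Since $n\geq2$, \eqref{tight} makes $\zeta_L(s)$ uniformly integrable. Hence \eqref{DL} and
\eqref{james}, at the point $(s,0,\dots,0)$, give
\begin{equation}\label{mean}
\E\,\zeta_*(s)=\sum_{j\geq0}\frac{\mu_js^j}{j!^2},\qquad\mu_j=\int_{U(n)}|U_{11}|^{2j}\,dU .
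\end{equation}

The operators $\mathcal D_j$ are homogeneous of degree $-1$, so the law of $\zeta_*(\rho\,\cdot)$ solves
\eqref{PDE} for each $\rho\geq0$. Returning to band matrices, Propositions \ref{limitPDE} and \ref{uniqueness}
show that under (F) or (G) every subsequential limit of $(\zeta_L,\rho_L)$ has the law of
\begin{equation}\label{structure}
\big(\zeta_*(\rho\,\cdot),\ \rho\big),\qquad\text{where $\rho\geq0$ is independent of $\zeta_*$}.
\end{equation}

\subsection{Fixed band width}
It remains to show that $\rho$ does not vanish and to find the law of the zero mode.

\begin{lemma}\label{identification}
Assume {\rm(F)}. Take a subsequence along which $(\zeta_L,\rho_L)$ converges in law to \eqref{structure} and $M$
converges in law to $M_\infty$. Then $M_\infty$ has the law of $\sqrt\rho\,U$, where $U$ is Haar distributed on
$U(n)$ and independent of $\rho$. Moreover $\rho\in[a-\delta,a+\delta]$ almost surely.
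\end{lemma}

\begin{proof}
The law of $M_\infty$ is invariant under left and right multiplication by $U(n)$, and it has compact support by
Proposition \ref{zeromode}. Let $q_b=(M_\infty^*M_\infty)_{bb}$ and $\bar q=n^{-1}\sum_bq_b=|M_\infty|^2/n$. By left
invariance, $(M_\infty)_{11}$ has the law of $\sqrt{q_1}\,U_{11}$ with $U$ independent of $q_1$.

Let $L\to\infty$ in \eqref{laplace} at the point $(s,0,\dots,0)$. Both sides are expectations of uniformly integrable
variables, by \eqref{gamma} and \eqref{tight}. With \eqref{mean} this yields
\[
\sum_{j\geq0}\frac{\mu_js^j}{j!^2}\,\E\rho^j=\sum_{j\geq0}\frac{\mu_js^j}{j!^2}\,\E q_1^j\qquad(s>0).
\]
So $\rho$ has the same moments as the bounded variable $q_1$, and hence the same law.

By Lemma \ref{secondmoment} and Fatou's lemma, $\E\rho^2\leq\E\bar q^2$. The $q_b$ are identically distributed, so
\[
\frac1n\sum_b\E(q_b-\bar q)^2=\E q_1^2-\E\bar q^2\leq0 .
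\]
Thus $q_1=\bar q$ almost surely. By right invariance, $|M_\infty v|^2=\bar q$ almost surely for a countable dense set
of unit vectors $v$. Therefore $M_\infty^*M_\infty=\bar q\,1_n$, where $\bar q$ has the law of $\rho$. The first claim
now follows from invariance, and the second from Proposition \ref{zeromode}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theoexp} and \ref{theostat}]
By tightness, it is enough to argue along a subsequence as in Lemma \ref{identification}. That lemma shows that
$r_L-\rho_L\to0$ in probability and that $\rho\geq a-\delta>0$. By \eqref{structure}, $\zeta_L(\cdot/r_L)$ converges in
law to $\zeta_*$. Its zeros are the points $-r_LN^2\sigma_j^2$, so Hurwitz's theorem gives Theorem \ref{theostat}.

For $s\in[0,\infty)^n$, Lemma \ref{identification}, \eqref{laplace} and \eqref{james} give
\[
\lim\frac{K_N(-s/N^2)}{K_N(0)}=\E\,e^{2\re\Tr hM_\infty}=\E\,\hyp(n;\rho s)=\lim\E_n\,\hyp(n;r_Ls).
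\]
For complex $s$, the ratio on the left has modulus at most $\E_n\prod_j\zeta_L(|s_j|)$, which is locally bounded by
\eqref{tight}. Vitali's theorem completes the proof of Theorem \ref{theoexp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoext}]
For $j\in I$, the eigenvalue of $G_s$ on $u_j$ is at least $N/(2\sqrt s)$. So for every $f:\Lambda\to\C$ of mean zero,
Lemma \ref{resolvent} gives
\[
\E_n\sum_{j,l\in I}|u_j^*fu_l|^2\leq\frac{4s}{N^2}\,\E_n\Tr(G_sfG_s\bar f)\leq\frac{C\|f\|_*^2}{N^2}.
\]
If $|f|\leq1$ then $\|f\|_*^2\leq CL^2N$, which proves the second bound. For the first, write
\[
\sum_x|u_j(x)|^4=\frac1N+\frac1N\sum_{p\neq0}|u_j^*e_pu_j|^2 ,
\]
and use $|I|\leq\zeta_L(s)$ together with $N^{-2}\sum_{p\neq0}\|e_p\|_*^2\leq1+g_L$. For the vectors $v_j$, replace
$G_s$ by $\tilde G_s$.
\end{proof}

\subsection{Varying band width}

\begin{proof}[Proof of Theorem \ref{theothreshold}]
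Under (G) we have $\rho=a$ in \eqref{structure}, and this gives the limit of the singular values. By Proposition
\ref{zeromode} and unitary invariance, $M$ converges in law to $\sqrt a\,U$. The limit of $K_N$ follows from
\eqref{laplace}, \eqref{james} and Vitali's theorem.

If $g_L\to\infty$, then $M\to0$ in probability, and the same argument gives $K_N(s/N^2)/K_N(0)\to1$. In particular
$\E_n\lambda_1^{-1}\leq\E_n\zeta_L(1)-1\to0$.
\end{proof}

\subsection{Generic parameters}
We average over the couplings, as is customary for spin glasses \cite{gg}.

\begin{proof}[Proof of Theorem \ref{theogeneric}]
Variances refer to $\la\cdot\ra$. For $\varphi\in C[0,4d]$ let
\[
T(\varphi)=\sum_p\varphi(\omega(p))\,|M_p|^2 ,\qquad\text{so that}\qquad|T(\varphi)|\leq\|\varphi\|_\infty\,\frac TN .
\]
For $\varphi_\nu(\omega)=\omega/(\nu+\omega)$ we have $T(\varphi_\nu)=(Q,A_\nu Q)/N$, and therefore
\[
N\Var T(\varphi_\nu)=-\frac\partial{\partial\varepsilon_\nu}\la T(\varphi_\nu)\ra .
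\]
Since $0\leq\la T(\varphi_\nu)\ra\leq n^2+n$, the average of $\Var T(\varphi_\nu)$ over $\varepsilon$ is at most
$C/(c_\nu N)$.

Similarly, \eqref{gamma} gives $\Var T\leq(n^2+n)N+\Var\mathsf j$. Here $\Var\mathsf j=0$ if $z=0$. Otherwise
$\Var\mathsf j$ is minus the derivative of the mean of $\mathsf j$ with respect to $\log|z|^2$. As
$0\leq\mathsf j\leq nN$, the integral of $\Var(T/N)$ over the unit disc is at most $C/N$.

These bounds are summable in $L$. So for almost every $(\varepsilon,z)$, and for $z=0$ and almost every $\varepsilon$,
the variances of $T/N$ and of all the $T(\varphi_\nu)$ tend to zero. Fix such parameters, and assume (F).

The functions $\varphi$ with $\Var T(\varphi)\to0$ form a closed subspace of $C[0,4d]$. It contains every $\varphi_\nu$.
It also contains the symbol of $S^{-1}$, whose value at $\omega=0$ is $1$. Let $\kappa$ be a signed measure annihilating
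this subspace. The function $\nu\mapsto\int\omega(\nu+\omega)^{-1}d\kappa(\omega)$ is analytic at infinity and vanishes
at the positive integers, so $\omega\,d\kappa=0$. Then $\kappa$ is a point mass at $0$, and its mass must be zero. Thus
the subspace is all of $C[0,4d]$.

Take $0\leq\varphi\leq1$ with $\varphi(0)=1$ and support in $[0,t^2]$. By \eqref{IR}, the $L^2$ norm of
$T(\varphi)-|M|^2$ is at most $Ct^{d-2}$. As $t$ is arbitrary, $\Var|M|^2\to0$. By Lemma \ref{identification}, every
subsequential limit law of the bounded variables $r_L$ is a point mass, which proves the theorem.
\end{proof}

\section{Concluding remarks}\label{secremarks}

The assumption $n\geq2$ was used in Lemma \ref{resolvent}, where two determinants produce an $L^2$ norm, and for the
uniform integrability of $\zeta_L$. The special form of the profile matters chiefly through Gaussian domination. The
complex structure of the entries is essential in Lemma \ref{selfaveraging}, so real and Hermitian band matrices require a
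further idea.

A fluctuating $r_L$ would mean that the dual spin system has coexisting ordered phases with different magnetizations.
Theorem \ref{theogeneric} excludes this for almost all parameters, but not for a prescribed value such as
$\varepsilon=0$.

\medskip
\noindent\textbf{Conjecture}: \textit{For given $d\geq3$, $n$ and $z$, for all large enough $W$ and for every
$\varepsilon$, the scale factor $r_L$ converges in $\PP_n$-probability to a constant.}

\end{document}
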